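\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbT}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\conv}{conv}

\title[Learning a parabolic equation from one patch]{What does one small patch of one trajectory reveal about a parabolic equation?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{PDE learning, passive measurement, parabolic PDE, unknown initial data, unique continuation}
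\subjclass[2020]{35R30, 35K10, 58J35}

\begin{document}

\begin{abstract}
We study the identification of a second order parabolic equation on a torus, or on any closed manifold of dimension at least two, from one solution. The initial data are unknown, and the solution is recorded on an arbitrarily small patch during an arbitrary time window. For every smooth operator and generic initial data, we prove that the record determines the manifold and the anisotropic diffusion tensor everywhere, up to a change of coordinates. The drift, the reaction coefficient and the initial data are determined up to gauge in the geodesic convex hull of the observed set, and in general not beyond it. In particular, finitely many arbitrarily small patches determine the whole equation. We assume no self-adjointness, no simplicity of the spectrum and no geometric control condition.
\end{abstract}

\maketitle

\section{Introduction}
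Diffusion equations describe the spreading of heat, pollutants and populations. Their coefficients are often unknown and have to be learned from observations. Regression methods \cite{RBPK} do this by fitting the equation at the points where the solution has been measured. He, Zhao and Zhong \cite{HZZ} stressed how little is usually available: the event happens once, nobody chooses its initial state, and a few local sensors begin to record after a delay. They showed that a parabolic trajectory stays close to a space of very low dimension, and that random initial data nevertheless identify the coefficients at the observed points. This leaves open what such a record says about the equation \emph{away} from the sensors.

Earlier work on this question falls into two groups. In the first, the input is known or can be chosen. If all sources in an open set are available, the boundary control method recovers the Riemannian manifold \cite{BK,KKL,HLOS}. One known input can suffice for a potential \cite{IY}, or for a finite dimensional class of models \cite{ASS,BHOT}. In the second group, the measurement is passive and the initial state is unknown. There are results in one dimension \cite{SM,F}, and in higher dimensions under structural assumptions on the unknowns \cite{CJLLT,CJLTZ}.

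The closest results are spectral. Feizmohammadi and Krupchyk \cite{FK} recover a potential and the initial state from one passive measurement when the metric is known. They need simple high eigenvalues, an observability condition such as geometric control, and an observed set that contains a point together with all points farthest from it. Under geometric conditions on the observed set, Feizmohammadi, Krupchyk and Uhlmann \cite[Theorem 1.11]{FKU} recover a metric from its eigenvalues and unnormalized eigenfunctions. This route meets three obstacles. A trajectory shows only one function from each eigenspace, which is very little for an operator with constant coefficients. A general drift destroys orthogonality. Finally, on a general open set the unnormalized spectral data do not determine the metric (Remark~\ref{rem:spectral}).

In this work we treat every smooth second order operator and every nonempty open observed set $\omega$. For generic initial data, in the sense of Baire, we prove the following.
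\begin{enumerate}
\item The record determines the manifold and the diffusion metric \emph{everywhere} (Theorems~\ref{thm:minimal} and~\ref{thm:metric}).
\item It determines the drift, the reaction coefficient and the initial data, up to gauge, in the geodesic convex hull of $\omega$ (Theorem~\ref{thm:hull}). Finitely many arbitrarily small patches therefore determine the whole equation (Corollary~\ref{cor:finite}).
\item The convex hull cannot be enlarged in general (Theorem~\ref{thm:sharp}).
\end{enumerate}
Under its own hypotheses, \cite{FK} also recovers the potential outside the convex hull. Our results do not contain that statement.

The main new step is Theorem~\ref{thm:virtual}. Suppose that a competing model reproduces one generic trajectory. We show that models arbitrarily close to it then reproduce every trajectory whose initial state satisfies finitely many linear conditions. This lets us place a virtual source at any point, however far it is from the sensors. Its distance from the sensors is read off by Tataru's unique continuation theorem. That use of Tataru's theorem, and the representation of a manifold by distance functions, come from the boundary control method \cite{KKL,HLOS}.

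Throughout, $M$ is a closed connected smooth manifold of dimension $d\ge2$, for example $\bbT^d=\bbR^d/(2\pi\mathbb Z)^d$. We fix an integer $m\ge0$ and consider real solutions of
\begin{equation}\label{eq:model}
\partial_tu=-\cL u\quad\text{on }M\times(0,\infty),\qquad u(\cdot,0)=u_0\in H^m(M).
\end{equation}
Here $\cL$ is a strongly elliptic second order operator with smooth real coefficients independent of time. It can be written uniquely as
\begin{equation}\label{eq:operator}
\cL v=-\Delta_gv+2\langle\alpha,dv\rangle_g+Vv,
\end{equation}
where the metric $g$ is the inverse of the diffusion tensor, $\alpha$ is a one-form and $V$ is a function. The record is $u|_{\omega\times I}$, where $I\subset(0,\infty)$ is a nonempty open interval.

\begin{remark}
Two changes of the model never affect the record. One is a diffeomorphism that fixes $\omega$. The other is a gauge transformation $u\mapsto e^\Phi u$, $\cL\mapsto e^\Phi\cL e^{-\Phi}$ with $\Phi=0$ on $\omega$. A gauge transformation replaces $\alpha$ by $\alpha+d\Phi$ and preserves $g$ and
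\[
q:=V+|\alpha|_g^2-\operatorname{div}_g\alpha .
\]
\end{remark}

\section{Data generated by a generic trajectory}
In this section we define the generic set of initial data and construct the virtual sources.

\subsection{Preliminaries}
We write $\rho$ for the distance of $g$. Objects attached to other operators $\cL'$, $\cL''$ carry the same primes. A pair $(x,y)$ is \emph{regular} if $x\ne y$ and $y$ is not in the cut locus of $x$. This is an open and symmetric condition, and for fixed $y$ it holds for a dense set of $x$. A regular pair is joined by a unique minimizing geodesic, and $\rho$ is smooth near it. For fixed $y$, the direction at $y$ of this geodesic is an open map of $x$ into the unit sphere.

Fix an integer $\ell$ with $m-2\ell<-d/2$, and put $H^-=H^{m-2\ell}$. This space contains the point masses $\delta_y$. Limits of smooth operators will only have $C^r$ coefficients. We use the classical facts below in a bounded range of Sobolev spaces and for a bounded number of terms of an expansion. They hold for $C^r$ coefficients when $r$ is large in terms of $d,m,\ell$, and we fix such an $r$.

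The \emph{wave generated by} $f\in H^-$ is the solution of
\[
(\partial_s^2+\cL)w=0,\qquad w|_{s=0}=f,\qquad\partial_sw|_{s=0}=0.
\]
It is even in $s$, grows at most exponentially in $H^-$, and vanishes where $|s|<\rho(x,\supp f)$. The heat flow is obtained from it by the formula \cite{Kannai}
\begin{equation}\label{eq:kannai}
e^{-t\cL}f=\frac1{\sqrt{4\pi t}}\int_\bbR e^{-s^2/4t}w(s)\,ds.
\end{equation}

\begin{theorem}[Tataru \cite{T}; see \cite{KKL,LL} for this global form]\label{thm:tataru}
Let $U\subset M$ be open. If an $H^2_{\rm loc}$ solution of $(\partial_s^2+\cL)w=0$ vanishes on $U\times(-T,T)$, then it vanishes where $\rho(x,U)+|s|<T$.
\end{theorem}

\begin{theorem}[Keldysh; see {\cite[Chapter V, \S8]{GK}}]\label{thm:keldysh}
For smooth $\cL$, the generalized eigenfunctions of $\cL$ span a dense subspace of $L^2(M;\mathbb C)$.
\end{theorem}

For large $c$, the isomorphism $(\cL+c)^{-k}:L^2\to H^{2k}$ preserves this span. Taking real parts, we see that the functions annihilated by $p(\cL)$ for some real monic polynomial $p$ are dense in $H^m(M)$.

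We also use weak unique continuation on a connected open set. A solution of a smooth second order elliptic equation with real principal part that vanishes on a nonempty open subset $U$ is zero \cite{A}. Likewise, a solution of $\partial_tu=-\cL u$ that vanishes on $U\times(0,\infty)$ is zero \cite{SS}.

The last tool is Hadamard's construction \cite[\S17.4]{H}. Let $g$ be smooth and let $W(s,x,y)$ be the wave generated by $\delta_y$. Near the front $s=\rho(x,y)$ over a regular pair,
\begin{equation}\label{eq:hadamard}
W(s,x,y)\sim\sum_{j\ge0}A_j(x,y)\,\chi_j\big(s-\rho(x,y)\big),\qquad
\chi_j(\tau)=\frac{\tau_+^{\,j-(d+1)/2}}{\Gamma\big(j-\frac{d-1}2\big)}.
\end{equation}
The distributions $\chi_j$, $j\in\mathbb Z$, are defined by analytic continuation. They satisfy $\partial_\tau\chi_j=\chi_{j-1}$, and each is strictly more singular than the next. The expansion may be differentiated $2\ell$ times in $y$. It is valid over every regular pair because, near the front, only a thin neighborhood of the minimizing geodesic $\gamma$ from $y$ to $x$ influences $W$.

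The first transport equation gives
\begin{equation}\label{eq:A0}
A_0(x,y)=a_g(x,y)\exp\Big(\int_\gamma\alpha\Big),
\end{equation}
where $a_g>0$ depends only on $g$. If $\cL'$ has the same metric and $\alpha'-\alpha$ is closed near $\gamma$, then
\begin{equation}\label{eq:A1}
\frac{A_1'}{A_0'}-\frac{A_1}{A_0}=-\frac12\int_0^{\rho(x,y)}(q'-q)(\gamma(\tau))\,d\tau.
\end{equation}
Indeed, a gauge transformation removes $\alpha'-\alpha$ near $\gamma$ without changing $A_1'/A_0'$. The second transport equations then differ only by the term $(q'-q)A_0$.

\subsection{Matching trajectories}
When two manifolds are compared, the observed sets are identified by a given diffeomorphism, and we regard them as one common open subset.

\begin{definition}
Let $Z$ be a common open subset of $M$ and $M'$. We say that $(\cL,f)$ and $(\cL',f')$ \emph{match on} $Z$ if $e^{-t\cL}f=e^{-t\cL'}f'$ on $Z$ for all $t>0$.
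\end{definition}

Solutions are analytic in $t>0$. Hence two trajectories have the same record on $\omega\times I$ exactly when they match on $\omega$.

\begin{lemma}\label{lem:match}
Suppose that $(\cL,f)$ and $(\cL',f')$ match on $Z$, where $f,f'\in H^-$.
\begin{enumerate}
\item Let $c$ be large, and let $F(z)$ be a finite linear combination of powers $(z+c)^j$ with integers $j\le\ell$. If $f,f'\in H^m$, then $(\cL,F(\cL)f)$ and $(\cL',F(\cL')f')$ match on $Z$.
\item The waves generated by $f$ and $f'$ agree on $Z\times\bbR$.
\item $\rho(x,\supp f)=\rho'(x,\supp f')$ for every $x\in Z$.
\end{enumerate}
One value of $c$ works for all operators in a $C^r$-compact set.
\end{lemma}
\begin{proof}
Differentiation in $t$ applies $-\cL$ to the initial state. The operation $u(t)\mapsto\int_0^\infty e^{-c\tau}u(t+\tau)\,d\tau$ applies $(\cL+c)^{-1}$. The integral converges for $c$ above a bound given by the $L^2$ energy estimate, and this bound is uniform on compact sets of operators. Both operations preserve equality on $Z$, which proves (1).

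By \eqref{eq:kannai}, the difference $v$ of the two waves on $Z$ satisfies $\int_0^\infty e^{-\tau s^2}v(s)\,ds=0$ for all $\tau>0$. Injectivity of the Laplace transform gives (2).

For (3), let $T(x)$ be the supremum of those $T\ge0$ for which $w$ vanishes near $\{x\}\times(-T,T)$. Finite speed of propagation gives $T(x)\ge\rho(x,\supp f)$. If $0<T<T(x)$, then $w=0$ on $U\times(-T,T)$ for some neighborhood $U$ of $x$. Mollifying $w$ in $s$ gives $H^2_{\rm loc}$ solutions, by elliptic regularity. We apply Theorem~\ref{thm:tataru} to them and remove the mollifier, and find that $f=0$ on the open ball of radius $T$ about $x$. Thus $T(x)=\rho(x,\supp f)$. By (2), $T(x)$ is the same for both waves.
\end{proof}

\subsection{Generic initial data}
Fix a smooth operator $\cL$ on $M$. We impose two conditions on $u_0$. The first identifies $\cL$ on the observed set. It is a version at positive times of the rank condition in \cite[\S3.3]{HZZ}.

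\begin{lemma}\label{lem:local}
There is a residual set $\cG_0\subset H^m(M)\setminus\{0\}$ with the following property. If $u_0\in\cG_0$ and $(\cL,u_0)$ matches $(\cL',u_0')$ on an open set, then $\cL=\cL'$ on that set.
\end{lemma}
\begin{proof}
Fix $x\in M$ and let $\nu=\binom{d+2}2$. We first construct $v\in C^\infty(M)$ such that the $2$-jets of $\cL^{2i}v$ at $x$, $0\le i<\nu$, form a basis of the space of $2$-jets. We proceed by induction on $i$. Adding to $v$ a function that is $O(\rho(x,\cdot)^{4i})$ does not affect the jets with smaller index. It can change the $2$-jet of $\cL^{2i}v$ arbitrarily, because the principal part of $\cL^{2i}$, frozen at $x$, maps homogeneous polynomials of degree $4i+e$ onto those of degree $e$. We use this for $e=0,1,2$ in turn.

These jets are time derivatives at $t=0$ of the $2$-jet of $e^{-t\cL}v$ at $x$. Hence there are $t_1,\dots,t_\nu>0$ for which the determinant of the $2$-jets of $e^{-t_i\cL}u_0$ at $x$ is nonzero when $u_0=v$. This determinant is a continuous polynomial in $u_0\in H^m$, so it is nonzero on an open dense set. Let $\cG_0$ be the intersection of these sets over a countable dense set of points $x$.

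Where the trajectories match we have $(\cL-\cL')u=0$. Therefore the coefficients agree at a dense set of points, and by continuity on the whole open set.
\end{proof}

The second condition has to control all competing models at once. We organize them into countably many compact sets. Fix a countable base of $M$ consisting of balls with smoothly embedded closures. Let $\cZ$ be the collection of unions of two such balls with disjoint closures.

For $Z\in\cZ$, let $Z^+$ be the set of interior points of minimizing geodesics that join regular pairs in $Z$. Clearly $Z\subset Z^+$. The set $Z^+$ is open, since $x_2\mapsto\exp_{x_1}(\tau\exp_{x_1}^{-1}x_2)$ is a local diffeomorphism when $(x_1,x_2)$ is regular and $0<\tau<1$.

Up to diffeomorphism, there are only countably many closed $d$-manifolds $M'$ equipped with an embedding of $\overline Z$. Indeed, there are countably many diffeomorphism types, each space of embeddings is separable, and nearby embeddings differ by a diffeomorphism of $M'$. We fix representatives. A \emph{family} over $Z$ is one of the following sets of smooth operators of the form \eqref{eq:operator}:
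\begin{enumerate}
\item[(F1)] all operators on one of the representatives $M'$;
\item[(F2)] all operators on $M$ with metric $g$;
\item[(F3)] the operators in (F2) with $d\alpha'=d\alpha$ on $Z^+$.
\end{enumerate}

Let $\cC$ be a family and $R$ a positive integer. Take the members of $\cC$ for which $g'$, $(g')^{-1}$, $\alpha'$, $V'$ have $C^{r+1}$ norm at most $R$ in a fixed finite atlas, and let $\cC_R$ be their closure in $C^r$. This is a compact metric space. Let $\cK$ range over its closed balls with rational radii and centers in a fixed countable dense subset. Define $E(Z,\cK,R)$ as the set of $f\in H^m(M)$ such that
\[
(\cL,f)\text{ matches }(\cL'',f'')\text{ on }Z\quad\text{for some }\cL''\in\cK,\ \|f''\|_{H^m}\le R.
\]

\begin{definition}
The set $\cG(\cL)$ of \emph{generic initial data} consists of those $u_0\in\cG_0$ that lie on the boundary of none of the sets $E(Z,\cK,R)$.
\end{definition}

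This set does not depend on the observed set, the time window or the competing model.

\begin{lemma}
$\cG(\cL)$ is residual in $H^m(M)$.
\end{lemma}
\begin{proof}
There are countably many sets $E=E(Z,\cK,R)$, and the boundary of a closed set is nowhere dense. So it suffices to show that $E$ is closed. Let $f_i\in E$ converge to $f$, with matching pairs $(\cL_i'',f_i'')$. Along a subsequence, $\cL_i''\to\cL''\in\cK$ in $C^r$ and $f_i''\to f''$ weakly in $H^m$, with $\|f''\|_{H^m}\le R$. By the energy estimate and uniqueness of weak solutions, $e^{-t\cL_i''}f_i''\to e^{-t\cL''}f''$ as distributions. Hence $(\cL,f)$ matches $(\cL'',f'')$ on $Z$.
\end{proof}

\subsection{Virtual sources}
Let $\cL^*$ be the formal adjoint of $\cL$ with respect to the volume of $g$.

\begin{theorem}\label{thm:virtual}
Let $u_0\in\cG(\cL)$ and $Z\in\cZ$. Suppose that $(\cL,u_0)$ matches $(\cL',u_0')$ on $Z$, where $\cL'$ belongs to a family $\cC$ over $Z$ and $u_0'\in H^m$. Then for every $\eps>0$ there is a real monic polynomial $p$ with the following property. For each $f\in H^-(M)$ orthogonal to the finite dimensional space
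\[
N=\ker p(\cL^*)\subset C^\infty(M),
\]
there are $f''\in H^-$ and an operator $\cL''$ in the $C^r$-closure of $\cC$, at distance less than $\eps$ from $\cL'$, such that $(\cL,f)$ matches $(\cL'',f'')$ on $Z$.
\end{theorem}
\begin{proof}
Choose $R$ with $\cL'\in\cC_R$ and $\|u_0'\|_{H^m}\le R$. Choose one of the balls $\cK\subset\cC_R$ that contains $\cL'$ and has diameter less than $\eps$. Then $u_0\in E=E(Z,\cK,R)$. Since $u_0$ is generic, it is an interior point of $E$. By Theorem~\ref{thm:keldysh}, the interior of $E$ contains a function $u_*$ with $p(\cL)u_*=0$ for some real monic polynomial $p$.

Take $c$ as in Lemma~\ref{lem:match} for $\cL$ and all operators in $\cK$, and put
\[
F(z)=p(z)(z+c)^{\ell-\deg p}.
\]
The operator $F(\cL):H^m\to H^-$ is a compact perturbation of the isomorphism $(\cL+c)^\ell$. Its range is therefore the annihilator of $\ker F(\cL^*)=N$. Also $F(\cL)u_*=0$.

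Given $f\perp N$, write $f=F(\cL)v$ with $v\in H^m$. For small $\eta>0$ we have $u_*+\eta v\in E$. So $(\cL,u_*+\eta v)$ matches $(\cL'',v'')$ for some $\cL''\in\cK$ and $v''\in H^m$. Since $F(\cL)(u_*+\eta v)=\eta f$, Lemma~\ref{lem:match}(1) gives the claim with $f''=\eta^{-1}F(\cL'')v''$.
\end{proof}

\begin{remark}
The operator $\cL''$ depends on $f$, and there is no uniform bound on $f''$. We will only draw conclusions about $\cL''$ that survive the limit $\eps\to0$.
\end{remark}

\section{PDE identification from a single local observation}
We first recover the metric on the whole manifold. We then recover the lower order terms between the sensors.

\subsection{Identification of the diffusion metric}
For an open set $Z\subset M$, define
\[
\cD_Z(M,g)=\big\{\rho(\cdot,S)|_Z:\ S\subset M\text{ closed and nonempty}\big\}.
\]
The next theorem says that the true geometry is the smallest one that explains the record. The competing initial state is arbitrary.

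\begin{theorem}\label{thm:minimal}
Let $u_0\in\cG(\cL)$, and let $Z\in\cZ$ satisfy $\overline Z\subset\omega$. Then
\begin{equation}\label{eq:formula}
\cD_Z(M,g)=\bigcap\cD_Z(M',g'),
\end{equation}
where the intersection is over all smooth models $(M',\cL')$ that reproduce the record on $\omega\times I$ from some initial state in $H^m(M')$.
\end{theorem}
\begin{proof}
The true model occurs on the right. So we have to show that $\cD_Z(M,g)\subset\cD_Z(M',g')$ for every competing model. After a diffeomorphism, $\cL'$ belongs to a family (F1).

Fix $y\in M$. Apply Theorem~\ref{thm:virtual} with $\eps=1/i$, and let $N_i$ be the resulting space. As $N_i$ is finite dimensional, there is a nonzero smooth $f_i\perp N_i$ supported within distance $1/i$ of $y$. Let $(\cL_i'',f_i'')$ be a matching pair. By Lemma~\ref{lem:match}(3),
\[
\rho(x,\supp f_i)=\rho_i''(x,S_i)\quad\text{for }x\in Z,\qquad S_i=\supp f_i''.
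\]
In particular $S_i$ is nonempty. Along a subsequence, $S_i$ converges in the Hausdorff distance to a closed set $S_y\subset M'$. Since $g_i''\to g'$, we have $\rho_i''\to\rho'$ uniformly. Hence $\rho(\cdot,y)=\rho'(\cdot,S_y)$ on $Z$. For a general closed set $S\subset M$, use the closure of $\bigcup_{y\in S}S_y$.
\end{proof}

The right side of \eqref{eq:formula} depends only on the record. It remains to show that $\cD_Z$ determines the manifold. For distances to single points this is known \cite{KKL,HLOS}. We give the full argument, since we must first recognize the points among the closed sets.

\begin{lemma}\label{lem:touch}
Let $g=g'$ on a common open subset $Z$ of $M$ and $M'$. Let $(x,y)\in Z\times M$ be regular, and write $y=\exp_xv$ with $|v|=\rho(x,y)$. If $y'\in M'$ satisfies $\rho'(\cdot,y')\ge\rho(\cdot,y)$ near $x$, with equality at $x$, then $y'=\exp_x'v$.
\end{lemma}
\begin{proof}
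Let $\gamma$ be a unit speed minimizing geodesic from $x$ to $y'$. For small $\tau>0$,
\[
\rho(\gamma(\tau),y)\le\rho'(\gamma(\tau),y')=\rho(x,y)-\tau.
\]
The gradient of $\rho(\cdot,y)$ at $x$ is $-v/|v|$. Hence $\dot\gamma(0)=v/|v|$, and $\gamma$ has length $|v|$.
\end{proof}

\begin{lemma}\label{lem:distance}
Let $g=g'$ on a nonempty common open set $Z$. If $\cD_Z(M,g)=\cD_Z(M',g')$, then the identity of $Z$ extends to an isometry $M\to M'$.
\end{lemma}
\begin{proof}
Given $y\in M$, choose $x\in Z$ with $(x,y)$ regular. On $Z$ write $\rho(\cdot,y)=\rho'(\cdot,S')$, and let $y'\in S'$ be nearest to $x$. Next write $\rho'(\cdot,y')=\rho(\cdot,S)$, and let $z\in S$ be nearest to $x$. Then
\[
\rho(\cdot,y)\le\rho'(\cdot,y')\le\rho(\cdot,z)\quad\text{on }Z,
\]
with equalities at $x$. Lemma~\ref{lem:touch}, applied within $M$, gives $z=y$. Thus $\rho(\cdot,y)=\rho'(\cdot,y')$ on $Z$.

By symmetry, the maps $y\mapsto\rho(\cdot,y)|_Z$ and $y'\mapsto\rho'(\cdot,y')|_Z$ have the same image. They are continuous for the supremum norm, and injective by Lemma~\ref{lem:touch}. By compactness, they define a homeomorphism $\Psi:M\to M'$ with
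\begin{equation}\label{eq:psi}
\rho(x,y)=\rho'(x,\Psi(y)),\qquad x\in Z,\ y\in M.
\end{equation}
Taking $y=x$ shows that $\Psi$ fixes $Z$. If $(x,y)$ is regular, Lemma~\ref{lem:touch} gives $\Psi=\exp_x'\circ\exp_x^{-1}$ near $y$. So $\Psi$ is smooth.

Fix $y$, and differentiate \eqref{eq:psi} in $y$ for those $x\in Z$ for which both $(x,y)$ and $(x,\Psi(y))$ are regular. We find that the transpose of $D\Psi(y)$ maps a nonempty open set of unit covectors to unit covectors. Two quadratic forms that agree on an open cone are equal. Hence $D\Psi(y)$ is a linear isometry.
\end{proof}

\begin{theorem}[One patch determines the geometry]\label{thm:metric}
Let $\cL$ and $\cL'$ be any smooth operators \eqref{eq:operator} on closed connected manifolds $M$ and $M'$ with a nonempty common open subset $\omega$. Let $u_0\in\cG(\cL)$ and $u_0'\in\cG(\cL')$. If the solutions of \eqref{eq:model} agree on $\omega\times I$, then there is an isometry $\Psi:(M,g)\to(M',g')$ that is the identity on $\omega$.
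\end{theorem}
\begin{proof}
By Lemma~\ref{lem:local}, $g=g'$ on $\omega$. Take distinct points $x_1,x_2\in\omega$. Choose $Z\in\cZ$, and $Z'$ in the corresponding collection for $M'$, both containing $x_1,x_2$ and with closures in $\omega$. Apply Theorem~\ref{thm:minimal} to each of the two models and restrict to $Z\cap Z'$. This gives $\cD_{Z\cap Z'}(M,g)=\cD_{Z\cap Z'}(M',g')$. By Lemma~\ref{lem:distance}, there is an isometry that is the identity near $x_1$ and $x_2$. An isometry of connected manifolds is determined by its germ at $x_1$. It is therefore independent of $x_2$, and it fixes all of $\omega$.
\end{proof}

\begin{remark}
Some condition on $u_0'$ is necessary. A finite cover of $M$, with the lifted operator and initial state, produces the same record on a small patch. Formula \eqref{eq:formula} selects the true geometry among all such explanations.
\end{remark}

\subsection{Identification of the lower order terms and the initial data}
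From now on both operators act on $M$ and have the metric $g$. The idea is that a virtual point source between two sensors is confined from both sides. It can therefore only be imitated by a point source at the same place.

\begin{lemma}\label{lem:point}
Let $Z\in\cZ$, and let $y_0$ be an interior point of the minimizing geodesic of a regular pair $x_1,x_2\in Z$. There are neighborhoods $U_1\subset Z$ of $x_1$ and $Y$ of $y_0$, with $U_1\times Y$ consisting of regular pairs, and an open ball $O\subset M$, such that the following holds.

Let $y\in Y$ and $h\in C_c^\infty(O)$. Let $\cL''$ have the metric $g$ and $C^r$ coefficients, and let $f''\in H^-$. If $(\cL,\delta_y+h)$ matches $(\cL'',f'')$ on $Z$, then there is a constant $c_0\neq0$ with
\begin{equation}\label{eq:amplitudes}
A_j(x,y)=c_0A_j''(x,y),\qquad x\in U_1,\ j=0,1.
\end{equation}
\end{lemma}
\begin{proof}
Since $d\ge2$, there is $z\ne y_0$ close to $y_0$ with $\rho(x_1,z)=\rho(x_1,y_0)$. The minimizing geodesic from $x_1$ to $x_2$ is unique, so $\rho(x_2,z)>\rho(x_2,y_0)$. After moving $z$ slightly away from $x_1$, we have $\rho(x_i,z)>\rho(x_i,y_0)$ for both $i$.

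Choose a small ball $O$ about $z$, small open neighborhoods $U_i\subset Z$ of $x_i$, and a small neighborhood $Y$ of $y_0$. Put $U=U_1\cup U_2$. We can arrange that every $(x,y)\in U\times Y$ is regular and satisfies $\rho(x,\overline O)>\rho(x,y)$. After shrinking $Y$, each $y\in Y$ is an interior point of a minimizing geodesic from $x_1$ to a point of $U_2$.

Now let the matching pairs be given. By Lemma~\ref{lem:match}(3), $f''$ is supported in the closed set
\[
\Sigma=\{z\in M:\ \rho(x,z)\ge\rho(x,y)\text{ for all }x\in U\}.
\]
We claim that $y$ is isolated in $\Sigma$. Otherwise points of $\Sigma$ approach $y$ from some limiting unit direction $e$. Let $\theta(x)$ be the unit vector at $y$ that points along the minimizing geodesic to $x$. The first variation formula gives $\langle e,\theta(x)\rangle\le0$ for all $x\in U$. But $\theta(U)$ contains neighborhoods of two opposite unit vectors, which forces $e=0$. This proves the claim.

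Write $f''=f_1+f_2$, with $f_1$ supported at $y$ and $f_2$ supported in the compact set $\Sigma\setminus\{y\}$. By Lemma~\ref{lem:touch}, $\rho(x,z)>\rho(x,y)$ for all $z\in\Sigma\setminus\{y\}$ and $x\in U$. So the waves generated by $h$ and $f_2$ vanish near the front $\{s=\rho(x,y),\ x\in U_1\}$. By Lemma~\ref{lem:match}(2), near this front
\[
W(s,x,y)=P(\partial_y)W''(s,x,y).
\]
Here $P$ is the polynomial that represents $f_1$ in local coordinates. It is nonzero because $W$ is singular on the front. Its degree $n$ is at most $2\ell$ because $f_1\in H^-$.

Let $P_n$ be the top homogeneous part of $P$. By \eqref{eq:hadamard}, the leading term on the right is
\[
A_0''(x,y)\,P_n\big(-d_y\rho(x,y)\big)\,\chi_{-n}\big(s-\rho(x,y)\big).
\]
As $x$ ranges over $U_1$, the covector $d_y\rho(x,y)$ fills an open subset of the unit sphere. Hence this term is not identically zero. The leading term on the left is $A_0\chi_0$, so $n=0$. Thus $P$ is a constant $c_0$, and comparing the first two terms gives \eqref{eq:amplitudes}.
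\end{proof}

\begin{lemma}\label{lem:invariants}
Let $u_0\in\cG(\cL)$ and $Z\in\cZ$. Let $\cL'$ be a smooth operator with the metric $g$, and let $u_0'\in H^m$. If $(\cL,u_0)$ matches $(\cL',u_0')$ on $Z$, then $d\alpha'=d\alpha$ and $q'=q$ on $Z^+$.
\end{lemma}
\begin{proof}
Fix $y_0\in Z^+$, and take $x_1,x_2,U_1,Y,O$ as in Lemma~\ref{lem:point}. Let $N=\ker p(\cL^*)$ be any space given by Theorem~\ref{thm:virtual}. An element of $N$ that vanishes on $O$ is zero, by elliptic unique continuation applied to one linear factor of $p$ at a time. Hence every linear functional on $N$ is given by integration against a function in $C_c^\infty(O)$. In particular, for each $y\in Y$ there is $h\in C_c^\infty(O)$ with $\delta_y+h\perp N$.

Consequently, for each $y\in Y$, the identity \eqref{eq:amplitudes} holds for operators $\cL''$ arbitrarily close to $\cL'$. They can be taken in the closure of (F2), and in the closure of (F3) if $\cL'$ belongs to (F3).

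We first use (F2). By \eqref{eq:A0} and \eqref{eq:amplitudes}, the integral of $\alpha''-\alpha$ along the minimizing geodesic from $x$ to $y$ is independent of $x\in U_1$. Letting $\cL''\to\cL'$, we find that
\[
\Phi(y)=\int_x^y(\alpha'-\alpha),\qquad y\in Y,
\]
is independent of $x\in U_1$. Differentiating along the geodesic from $x$ through $y$ shows that $d\Phi$ and $\alpha'-\alpha$ agree on its tangent at $y$. These tangents fill an open set of directions, so $\alpha'-\alpha=d\Phi$ on $Y$. As $y_0$ was arbitrary, $d\alpha'=d\alpha$ on $Z^+$.

Thus $\cL'$ belongs to (F3), and we now use this family. Let $y\in Y$ lie on the geodesic from $x_1$ to $x_2$. The segment from $x_1$ to $y$ lies in the open set $Z^+$, where $\alpha''-\alpha$ is closed. By \eqref{eq:A1} and \eqref{eq:amplitudes}, the integral of $q''-q$ over this segment vanishes. In the limit, the same holds for $q'-q$. Differentiating with respect to the endpoint gives $q'(y_0)=q(y_0)$.
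\end{proof}

Let $\conv(\omega)$ be the smallest subset of $M$ that contains $\omega$ and contains every minimizing geodesic between two of its points.

\begin{theorem}[The equation in the convex hull]\label{thm:hull}
Let $u_0\in\cG(\cL)$. Let $\cL'$ be any smooth operator on $M$ with the metric $g$, and let $u_0'\in H^m(M)$ be arbitrary. If the solutions agree on $\omega\times I$, then there is a smooth function $\kappa>0$ on a neighborhood of $\conv(\omega)$, equal to $1$ on $\omega$, such that on this neighborhood
\begin{equation}\label{eq:gauge}
\cL'=\kappa\cL\kappa^{-1}\qquad\text{and}\qquad u'(\cdot,t)=\kappa\,u(\cdot,t)\quad\text{for all }t\ge0.
\end{equation}
In particular, this holds in the setting of Theorem~\ref{thm:metric} after pulling back by $\Psi$.
\end{theorem}
\begin{proof}
Let $G$ be the open set of points near which \eqref{eq:gauge} holds for some smooth $\kappa>0$. Since $u_0\ne0$, parabolic unique continuation shows that $u$ does not vanish on any cylinder $U\times(0,\infty)$ with $U$ open and nonempty. So the local functions $\kappa$ are unique, and they define one function on $G$. By Lemma~\ref{lem:local}, $\omega\subset G$ and $\kappa=1$ on $\omega$. It suffices to prove that every minimizing geodesic $\gamma$ with endpoints in $G$ lies in $G$.

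After shortening $\gamma$ slightly within $G$, its endpoints $x_1,x_2$ form a regular pair. Choose $Z\in\cZ$ with $x_1,x_2\in Z$ and $\overline Z\subset G$. Let $\tilde\kappa$ be a smooth positive function on $M$ that equals $\kappa$ on $Z$. Replace $(\cL',u_0')$ by $(\tilde\kappa^{-1}\cL'\tilde\kappa,\tilde\kappa^{-1}u_0')$. This does not change $G$. Now the operators are equal on $Z$ and the trajectories match there.

We have $\gamma\subset Z^+$. By Lemma~\ref{lem:invariants}, $q'=q$ and $\alpha'-\alpha=d\Phi$ on a thin connected, simply connected neighborhood $U$ of $\gamma$. We can take $\Phi=0$ near $x_1$. Then $\cL'=e^\Phi\cL e^{-\Phi}$ on $U$. The function $v=u-e^{-\Phi}u'$ solves $\partial_tv=-\cL v$ on $U\times(0,\infty)$ and vanishes near $x_1$ for all $t>0$. Hence $v=0$ on $U$ for $t>0$, and by continuity also for $t=0$. Thus $U\subset G$.
\end{proof}

\subsection{Identification with finitely many patches}

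\begin{corollary}\label{cor:finite}
For every $(M,g)$ there is a finite set $X\subset M$ with the following property. If $\omega\supset X$ in Theorem~\ref{thm:metric}, then $(\cL,u_0)$ and $(\cL',u_0')$ agree on the whole manifold, up to a diffeomorphism and a gauge transformation that are trivial on $\omega$. For the standard flat torus, two points suffice.
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:hull}, we only need $\conv(X)=M$. In normal coordinates at $y\in M$, take the $2^d$ points $\eps(\pm1,\dots,\pm1)$. Interpolate between them by short geodesics, one coordinate at a time. This gives a continuous map from $[-1,1]^d$ into their convex hull, of the form $\xi\mapsto\eps\xi+o(\eps)$. For small $\eps$, Brouwer degree shows that its image contains a neighborhood of $y$. Compactness of $M$ now gives $X$.

On the flat torus, take $X=\{0,(\pi,\dots,\pi)\}$. The minimizing geodesics between these points contain all the points $(\pm\frac\pi2,\dots,\pm\frac\pi2)$. Both half circles between $-\frac\pi2$ and $\frac\pi2$ are minimizing. Interpolating one coordinate at a time therefore fills $\bbT^d$.
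\end{proof}

For the usual convection-diffusion equation, no ambiguity remains.

\begin{corollary}
In Theorem~\ref{thm:metric}, let $M=M'=\bbT^d$, with $\omega$ identified with itself. Let
\[
\cL v=-\nabla\cdot(a\nabla v)+b\cdot\nabla v,\qquad\cL'v=-\nabla\cdot(a'\nabla v)+b'\cdot\nabla v,
\]
where $a,a'>0$ are scalar. Then $a=a'$ on $\bbT^d$, however small $\omega$ is. If $b=b'=0$, or if $\conv(\omega)=\bbT^d$, then $(a,b,u_0)=(a',b',u_0')$.
\end{corollary}
\begin{proof}
The isometry $\Psi$ is a conformal map of the flat torus. It is real analytic, by the Cauchy--Riemann equations if $d=2$ and by Liouville's theorem if $d\ge3$. As it fixes $\omega$, it is the identity, and so $a=a'$. If $b=b'=0$, unique continuation gives $u=u'$. If $\conv(\omega)=\bbT^d$, then \eqref{eq:gauge} gives $\cL'\kappa=\kappa\cL1=0$. The maximum principle then gives $\kappa=1$.
\end{proof}

\begin{remark}
The starting time need not be known. Remove from $\cG(\cL)$ the meager set of states that are smooth on some nonempty open set, and do the same for $\cL'$. If two such trajectories had the same record and different starting times, analyticity in time would make the later initial state smooth on $\omega$. The theorems also apply to waves with zero initial velocity recorded on $\omega\times(0,\infty)$, by \eqref{eq:kannai}.
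\end{remark}

\begin{remark}\label{rem:random}
Genericity can be made explicit among operators that are self-adjoint for some smooth density and have simple spectrum. Let $(\lambda_k,\phi_k)$ be the normalized eigenpairs of $\cL$. Suppose that $c_k=\langle u_0,\phi_k\rangle$ satisfies
\begin{equation}\label{eq:rough}
|c_k|\ge C^{-1}k^{-C}\quad\text{for some }C>0\text{ and all }k\ge1.
\end{equation}
Let $\Pi_k'$ be the spectral projection of $\cL'$ at $\lambda_k$. If the trajectories match on $Z$, uniqueness of Dirichlet series gives $c_k\phi_k=\Pi_k'u_0'$ on $Z$. For every $f\in H^-$, the orthogonal series $f'=\sum_kc_k^{-1}\langle f,\phi_k\rangle\Pi_k'u_0'$ converges as a distribution, by \eqref{eq:rough} and Weyl's law. Then $(\cL,f)$ matches $(\cL',f')$ on $Z$.

This implies $\cL=\cL'$ on $Z$, and it replaces Theorem~\ref{thm:virtual}, with $N=0$ and $\cL''=\cL'$. The order of $f'$ does not matter because $\cL'$ is smooth. So within this class all results of this section hold with \eqref{eq:rough} in place of $u_0\in\cG(\cL)$. By the Borel--Cantelli lemma, \eqref{eq:rough} holds almost surely for a Gaussian field with covariance $(1-\Delta_g)^{-\beta}$, $\beta>m+d/2$.
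\end{remark}

\section{Possible non-uniqueness outside the convex hull}
In this section we show that the difference between Theorems~\ref{thm:metric} and~\ref{thm:hull} is real. The example builds on the classical fact that reflecting a potential in one dimension preserves its spectrum.

Fix $0<\delta<\pi/2$ and let $\omega=\{|x_1|<\delta\}\subset\bbT^d$. For the flat metric, $\conv(\omega)=\omega$. Let $V(x_1)$ be smooth, even and $2\pi$-periodic. Assume that it is positive for $\delta<|x_1|<\pi/2$ and zero elsewhere in $[-\pi,\pi]$. Put $V'(x_1)=V(x_1+\pi)$. The two potentials differ at points arbitrarily close to $\omega$.

\begin{theorem}\label{thm:sharp}
Let $\cL=-\Delta+V$ and $\cL'=-\Delta+V'$. There is an isomorphism $J$ of $H^m(\bbT^d)$ such that $(\cL,f)$ matches $(\cL',Jf)$ on $\omega$ for every $f$. In particular, for a residual set of $u_0$, the same record is produced by $u_0\in\cG(\cL)$ and by $Ju_0\in\cG(\cL')$.
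\end{theorem}
\begin{proof}
The operator $-\partial_1^2+V$ on the circle has a real orthonormal eigenbasis $(\lambda_k,\phi_k)$ in which every $\phi_k$ is even or odd. The functions $\psi_k=\phi_k(\cdot+\pi)$ form an orthonormal eigenbasis for $V'$, with the same eigenvalues and parities. On $(-\delta,\delta)$, both $\phi_k$ and $\psi_k$ are nonzero solutions of $-\partial_1^2v=\lambda_kv$ with the same parity. Hence $\phi_k=\mu_k\psi_k$ there, for some $\mu_k\ne0$.

For $\lambda_k>0$, the function $e_k=(\partial_1\phi_k)^2+\lambda_k\phi_k^2$ satisfies
\[
|\partial_1e_k|=2|V\phi_k\partial_1\phi_k|\le\|V\|_\infty\lambda_k^{-1/2}e_k.
\]
Therefore $\mu_k^2=e_k(0)/e_k(\pi)\to1$. Write $x=(x_1,\hat x)$ and define
\[
J\big(\phi_k(x_1)e^{i\xi\cdot\hat x}\big)=\mu_k\psi_k(x_1)e^{i\xi\cdot\hat x},\qquad\xi\in\mathbb Z^{d-1}.
\]
This map preserves real functions, eigenvalues and restrictions to $\omega$. The numbers $|\mu_k|$ are bounded above and below, and the $H^m$ norm is equivalent to the spectral norm of either operator. So $J$ is an isomorphism with the stated property. Finally, $\cG(\cL)\cap J^{-1}\cG(\cL')$ is residual.
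\end{proof}

The identity is the only isometry that fixes $\omega$, and $q=V$ is gauge invariant. Hence the two equations are not equivalent on any neighborhood of $\overline\omega$.

\begin{remark}\label{rem:spectral}
Take instead $\cL=-\partial_1^2-a(x_1)\Delta_{\hat x}$ with $a=1+V$, and define $\cL'$ with $a'=1+V'$. The parity argument applies to each Fourier mode $\xi$. It shows that $\cL$ and $\cL'$ have the same eigenvalues and have eigenbases that agree on $\omega$. However, no isometry between their metrics fixes $\omega$. Indeed, the $x_1$-lines are unit speed geodesics of both metrics, so such an isometry would be the identity. Thus Theorem~\ref{thm:metric} cannot be deduced from eigenvalues and unnormalized eigenfunctions alone. Ylinen \cite{Y} proves non-uniqueness for the related problem in which sources and receivers lie in disjoint sets.
\end{remark}

\section{Conclusion}
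We have determined how much of a second order parabolic equation can be learned from a local record of one generic trajectory with unknown initial data. The diffusion metric is determined everywhere. The lower order terms and the initial state are determined in the convex hull of the sensors, and in general no further.

The results concern exact data and give no stability estimate. For general operators, genericity is meant in the sense of Baire, and we have an almost sure statement only in the setting of Remark~\ref{rem:random}. Operators of higher order are not covered, because the proof relies on finite speed of propagation for the associated wave equation.

\end{document}
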